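\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\gt}{{\widetilde g}}
\newcommand{\Rt}{{\widetilde R}}
\newcommand{\gb}{{\overline g}}
\newcommand{\Gh}{{\widehat\Gamma}}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tf}{\operatorname{tf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\area}{\operatorname{area}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
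\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Closed Bach-Flat Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

On a closed four-manifold, the integral of the squared length of the Weyl
tensor depends only on the conformal class of the metric. Its
Euler--Lagrange equation was written down by Bach \cite{Ba} in 1921, and the
solutions are called Bach-flat. They are the natural candidates for
canonical conformal structures in dimension four.

Two sources of solutions are classical. A metric is Bach-flat if it is
conformal to an Einstein metric on a dense open set, or if one of the two
halves $W^\pm$ of its Weyl tensor vanishes. Each of these conditions is of
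lower order than Bach's equation, and each has many solutions on closed
manifolds. Locally there are other Bach-flat metrics \cite{S}, and there are
even complete homogeneous ones \cite{AGS}. Whether a \emph{closed} manifold
can carry a Bach-flat Riemannian metric of any other kind is a long-standing
question; see \cite[Chapter 4, \S H]{Be}, \cite{AGS}, \cite{L2}. To our
knowledge no example has been found.

In this paper we construct such metrics. We obtain infinitely many closed
four-manifolds with Bach-flat metrics for which no nonempty open set is
conformally Einstein, self-dual or anti-self-dual (Theorem~\ref{main}).

Our point of view is that of the ambient metric of Fefferman and Graham
\cite{FG}. They associate to a conformal $n$-manifold a homogeneous Lorentz
metric in $n+2$ dimensions which is Ricci-flat to high order. For $n$ even,
the recursion which produces it is stopped at order $n/2$ by a conformally
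invariant tensor $\cO$, and for $n=4$ this is the Bach tensor. The
recursion tells us how to linearize the equation $\cO=0$, and the holonomy
of the ambient connection tells us whether a solution is conformally
Einstein. Both are available for every even $n\geq 4$, and we prove the
theorem in this generality.

The construction begins with the flat model. The ambient space of the round
sphere $S^n$ is Minkowski space, which we split as
$$
\R^{n+1,1}=\R^{3,1}\oplus\C^m,\qquad n=2m+2.
$$
A Kleinian group $\Gamma$ acting on the first summand gives a closed
conformally flat orbifold with an action of $U(m)$. We twist the second
summand by a line bundle whose curvature is $\ep$ times a fixed 2-form. A
line bundle with this curvature exists only for special values of $\ep$, and
only after passing to a finite cover. However, on $U(m)$-invariant metrics
the twisted equation $\cO=0$ makes sense on the original orbifold for every
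real $\ep$. We can therefore solve it for small $\ep$ by the implicit
function theorem, and choose the cover afterwards. This is explained in
Section~\ref{twist}.

The main work is to show that the linearized equation has only trivial
invariant solutions. We do this in Section~\ref{linear}. For deformations
which twist the second summand, the ambient recursion can be solved
explicitly, and it factors the linearized operator into nonnegative
operators on a hyperbolic 3-manifold. For the other deformations, the limit
set of $\Gamma$ is a removable singularity. What remains is a cohomology
group of $\Gamma$, which vanishes for our choice of $\Gamma$. The nonlinear
equation is solved in Section~\ref{exist}. In Section~\ref{holonomy} we show
that the ambient holonomy of the solutions is the whole Lorentz group. The
reason is that the holonomy algebra is normalized by a group close to
$\Gamma\times U(m)$, while the twist produces curvature which mixes the two
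summands.

Several earlier constructions are related to ours. LeBrun \cite{L1} built
self-dual metrics on circle bundles over domains in hyperbolic 3-space, with
the circles collapsed at infinity, and our four-manifolds have a similar
shape. For a Fuchsian group one gets ruled surfaces. Bach-flat K\"ahler
metrics on these are known \cite{L2}, but by a theorem of Derdzi\'nski
\cite{De} a Bach-flat K\"ahler metric belongs to one of the two classical
families. The use of an Euler class which is small compared with the Euler
characteristic goes back to Gromov, Lawson and Thurston \cite{GLT}. Gursky
and Viaclovsky \cite{GV} obtained by gluing new closed critical metrics of
$\int|W|^2+c\int R^2$, for certain values of $c$. For $n\geq 6$, closed
solutions of $\cO=0$ which are not conformally Einstein are already provided
by the Einstein products of Gover and Leitner \cite{GL}. These have reducible
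ambient holonomy, and for $n=4$ they are conformally flat. Our factorization
is a relative of those of Matsumoto \cite{Ma} and of Case and Malchiodi
\cite{CM}, and we deal with the gauge freedom by the method of DeTurck
\cite{DT}.

The manifolds constructed here have a circle action and infinite fundamental
group. We do not address the existence of simply connected examples.

Metrics on $n$-manifolds are Riemannian throughout. Tensors are smooth unless
another regularity is specified. We write $\delta$ for the formal adjoint of
$d$, $\tf$ for the trace-free part, and $A\cdot B=A\otimes B+B\otimes A$ for
1-forms $A$, $B$.

\section{Obstruction and Holonomy}\label{setup}

Let $g$ be a metric on a manifold $M$ of even dimension $n\geq 4$. Consider
metrics near $\{\rho=0\}$ in $\R_+\times M\times\R$ of the form
\begin{equation}\label{normal}
\gt=2\rho\,dt^2+2t\,dt\,d\rho+t^2g_\rho,\qquad g_\rho|_{\rho=0}=g,
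\end{equation}
and let $\Rt_{ij}$ denote the components of $\Ric(\gt)$ tangent to $M$. We
recall some facts from \cite[\S3]{FG}. The requirement
$\Rt_{ij}=O(\rho^{n/2-1})$ determines the Taylor coefficients of $g_\rho$ of
order less than $n/2$, each by the inversion of a linear algebraic map. The
trace-free part of $\rho^{1-n/2}\Rt_{ij}|_{\rho=0}$ is then independent of
the later coefficients. Up to a fixed nonzero factor it is the
\emph{obstruction tensor} $\cO(g)$.

By \cite[Theorem 3.8]{FG}, $\cO$ is a natural tensor, it is trace-free and
divergence-free, it satisfies
$\cO(e^{2\Upsilon}g)=e^{(2-n)\Upsilon}\cO(g)$, and it vanishes for
conformally Einstein metrics. In terms of the Schouten tensor $P$,
\begin{equation}\label{leading}
\cO_{ij}=(\nabla^l\nabla_l)^{n/2-2}
\left(\nabla^k\nabla_kP_{ij}-\nabla_i\nabla_jP_k{}^k\right)+\cdots,
\end{equation}
where the omitted terms are nonlinear in curvature and contain fewer
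derivatives. For $n=4$, $\cO$ is the Bach tensor. By \cite{GH}, $\cO$ is a
constant multiple of the gradient of the total $Q$-curvature.

Suppose that $g$ is conformally flat. Denote by $\cO'$ the linearization of
$\cO$ at $g$, acting on trace-free symmetric 2-tensors, and set
$K\xi=\tf(\mathcal L_\xi g)$ for a vector field $\xi$. The properties above
give
\begin{equation}\label{complex}
\cO'K=0,\qquad K^*\cO'=0,\qquad (\cO')^*=\cO'.
\end{equation}
When we rescale $g$, we always rescale such tensors $h$, $\varphi$ by the
same factor. The equations $\cO'h=0$ and $h=K\xi$, the pointwise norm $|h|$,
and the integral $\int\langle h,\cO'\varphi\rangle\,dv$ are then unchanged.

For any metric $g$, let $\cT\cong\R\pa_t\oplus TM\oplus\R\pa_\rho$ be the
restriction of the ambient tangent bundle to $\{t=1,\rho=0\}\cong M$. The
Levi-Civita connection of $\gt$ induces a connection on $\cT$, which we call
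the \emph{ambient connection}. Its coefficients involve only $g$, its
Levi-Civita connection, and $P$. Its curvature $\Rt$ is made up of the Weyl
and Cotton tensors \cite[\S6]{FG}. The dilation vector $T=\pa_t$ is null,
$T^\perp/\R T=TM$, and
\begin{equation}\label{weyl}
\Rt(u,v,w,w')=W(u,v,w,w'),\qquad u,v\in TM,\quad w,w'\in T^\perp.
\end{equation}
The ambient connection is isomorphic to the standard tractor connection
\cite{CG}. So its holonomy is conformally invariant, and an Einstein metric
in the conformal class gives a nonzero parallel section \cite{BEG}.

The main result of this paper is the following.

\begin{theorem}\label{main}
Let $n\geq 4$ be even. There are closed connected oriented Riemannian
$n$-manifolds $(M_j,g_j)$, $j\geq 1$, with Euler characteristics
$\chi(M_j)\to-\infty$, such that:
\begin{enumerate}
\item $\cO(g_j)=0$.
\item Over every nonempty connected open subset of $M_j$, the ambient
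connection has holonomy algebra $\so(n+1,1)$. In particular, no such subset
is conformally Einstein.
\item If $n=4$, both $W^+$ and $W^-$ are nonzero on a dense open subset of
$M_j$.
\end{enumerate}
\end{theorem}

\noindent
By \cite[Theorem 3.10]{FG}, condition (1) implies that $(M_j,[g_j])$ has a
smooth ambient metric which is Ricci-flat to infinite order. For $n=4$ the
manifolds $M_j$ with $\chi(M_j)<0$ admit no Einstein metric at all, by the
Gauss--Bonnet formula.

To pass from statements at one point to statements on every open set, we use
the following well-known fact. The argument is that of \cite{DK}.

\begin{lemma}\label{analytic}
If $\cO(g)=0$, then near each point there are coordinates in which some
metric conformal to $g$ is real-analytic.
\end{lemma}

\begin{proof}
On a small ball the conformal Laplacian annihilates a positive function, so
we may assume that $g$ is scalar-flat. In harmonic coordinates,
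$\Ric_{ij}=-\frac12g^{kl}\pa_k\pa_lg_{ij}$ modulo terms of lower order. By
\eqref{leading}, the equation $\cO=0$ is then an analytic system with
principal part $(g^{kl}\pa_k\pa_l)^{n/2}g_{ij}$. Its solutions are analytic
by \cite{Mo}.
\end{proof}

\section{Twisted Metrics}\label{twist}

Write $n=2m+2$, and regard $S^n$ as the space of forward null rays $[x,y]$
in $\R^{3,1}\oplus\C^m$. The group $SO_0(3,1)\times U(m)$ acts conformally.
We call the 2-sphere $\{y=0\}$ the \emph{axis}. Off the axis we can
normalize $\langle x,x\rangle=-1$ and $|y|=1$. This identifies the
complement of the axis with $H^3\times S^{2m-1}$, and the product
$$
g_\times=g_H+g_S
$$
of the hyperbolic and round metrics lies in the conformal class. The map
$\pi[x,y]=[x]$ identifies $S^n/U(m)$ with the closed ball $H^3\cup S^2$.
Stereographic projection from a point of the axis gives coordinates
$(z,y)\in\R^2\times\C^m$, in which the Euclidean metric is $|y|^2g_\times$.

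Let $V$ be the generator of the circle action $y\mapsto e^{i\theta}y$, and
set $\eta=g_S(V,\cdot)$. Let $\ka$ be complex conjugation on $\C^m$. It
normalizes $U(m)$ and reverses $V$. We call a tensor \emph{even} or
\emph{odd} according to its sign under $\ka$. The isotropy group in $U(m)$
of a point of $S^{2m-1}$ is $U(m-1)$. It follows that a $U(m)$-invariant
symmetric 2-tensor on $H^3\times S^{2m-1}$ is a sum
\begin{equation}\label{types}
k+f_1\,\eta\otimes\eta+f_2\,g_S+A\cdot\eta,
\end{equation}
where $k$, $f_1$, $f_2$, $A$ are pulled back from $H^3$. The last term is odd
and the others are even.

We first choose the Kleinian group.

\begin{lemma}\label{group}
There is a discrete subgroup $\Gamma\subset SO_0(3,1)$, with limit set
$\Lambda\subsetneq S^2$, having the following properties.
\begin{enumerate}
\item $\Gamma$ acts properly and cocompactly on
$D=H^3\cup(S^2\setminus\Lambda)$. The set $\Lambda$ has area zero, and the
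orbifold $(S^2\setminus\Lambda)/\Gamma$ has Euler characteristic $-1$.
\item $\Gamma$ acts irreducibly on $\R^{3,1}\otimes\C$.
\item $H^1(\Gamma;\so(3,1))=0$ and $H^1(\Gamma;\R)=0$.
\item There is a subgroup $\Gamma_0\subset\Gamma$ which acts faithfully and
cocompactly on a totally geodesic plane $\Pi\subset H^3$, preserving its
orientation, and there is a homomorphism $\varpi:\Gamma\to\Gamma_0$ which is
the identity on $\Gamma_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $4\times4$ matrix with diagonal entries $1$ and off-diagonal entries
$-\cos(\pi/4)$ has signature $(3,1)$. So it is the Gram matrix of a basis
$e_1,\dots,e_4$ of $\R^{3,1}$. Any two of the $e_i$ span a positive definite
plane, and any three span a subspace of signature $(2,1)$. The inequalities
$\langle x,e_i\rangle\leq0$ therefore define a regular tetrahedron with
dihedral angles $\pi/4$, whose edges meet $H^3$ and whose vertices lie
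outside the closed ball. Let $\cP$ be its intersection with the closed ball.

By Poincar\'e's theorem (see \cite{V}), the reflections $s_i$ in the $e_i$
generate a discrete group $\Gh$ with defining relations
$s_i^2=(s_is_j)^4=1$ and fundamental polyhedron $\cP\cap H^3$. Every point of
$\cP$ lies on at most two faces and so has finite stabilizer. Hence $\cP$ is
a compact fundamental domain for $\Gh$ on $D$. Let $\Gamma$ be the
orientation-preserving subgroup of $\Gh$. The limit set has area zero by
\cite{Ah}. The set $\cP\cap S^2$ consists of four triangles with angles
$\pi/4$, and the double of each has orbifold Euler characteristic $-1/4$.
This proves (1).

A $\Gh$-invariant subspace of $\R^{3,1}\otimes\C$ which is not orthogonal to
some $e_i$ contains $e_i$, and then contains all the $e_j$. So $\Gh$ acts
irreducibly. Since $\tr s_i=2\neq0$, this representation is not isomorphic
to its product with the sign character. Its restriction to $\Gamma$ is
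therefore irreducible.

Next let $u:\Gh\to\so(3,1)$ be a cocycle. On each finite subgroup it is a
coboundary. Thus $u(s_i)=B_i-s_iB_is_i$ for some $B_i\in\so(3,1)$. An element
of $\so(3,1)$ commutes with $s_i$ if and only if it annihilates $e_i$, so
$v_i=B_ie_i$ does not depend on the choice of $B_i$. As $s_i$ and $s_j$
generate a finite group, for any given pair we may choose $B_i=B_j$. This
shows that $\langle v_i,e_j\rangle+\langle e_i,v_j\rangle=0$. The linear map
$B$ defined by $Be_i=v_i$ thus lies in $\so(3,1)$, and $u(s_i)=B-s_iBs_i$ for
all $i$. Hence $H^1(\Gh;\so(3,1))=0$. The Hodge star identifies
$\so(3,1)=\Lambda^2\R^{3,1}$ with its product with the sign character. By
Shapiro's lemma, $H^1(\Gamma;\so(3,1))$ is therefore the sum of two copies of
$H^1(\Gh;\so(3,1))$. Also $H^1(\Gamma;\R)=0$, because $\Gamma$ is generated
by the torsion elements $s_is_j$.

Finally, $s_1,s_2,s_3$ act as the $(4,4,4)$ triangle group on the plane
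$\Pi=H^3\cap\operatorname{span}(e_1,e_2,e_3)$. Let $\Gamma_0$ be the subgroup
of words of even length. The assignment which fixes $s_1,s_2,s_3$ and sends
$s_4$ to $s_3$ respects the relations, and its restriction to $\Gamma$ is the
required $\varpi$.
\end{proof}

Set $\Omega=\pi^{-1}(D)=S^n\setminus\Lambda$. This is connected, and $\Gamma$
acts on it properly and cocompactly. A tensor on $\Omega$ will be called
\emph{invariant} if it is invariant under $\Gamma\times U(m)$. Fix an even
invariant metric $\gb$ in the round conformal class on $\Omega$. Fix also a
torsion-free normal subgroup $\Gamma'\subset\Gamma$ of finite index. Invariant
tensors descend to the closed manifold $\Omega/\Gamma'$, on which we define
their H\"older norms and their integrals.

We now define the twisting. Let $\al$ be a $U(m)$-invariant 1-form with
$\al(V)=0$. For a covariant tensor $S$, set
$$
S^\al(v_1,\dots,v_k)=S\big(v_1+\al(v_1)V,\dots,v_k+\al(v_k)V\big).
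$$
Then $(S^\al)^{\al'}=S^{\al+\al'}$, and the twist of a metric is a metric. If
$f$ is a $U(m)$-invariant function, let $R_f$ be the diffeomorphism
$p\mapsto e^{if(p)}p$. Differentiating $R_f$ shows that
\begin{equation}\label{gauge}
R_f^*S=S^{df}\qquad\text{if $S$ is $U(m)$-invariant.}
\end{equation}

The form we shall use is pulled back from $\Pi$. Choose $q_0\in\Pi$ and a
$U(m)$-invariant function $\zeta\geq0$ of compact support on $\Omega$ whose
$\Gamma$-translates have no common zero. Let $\psi(p)\in\Pi$ be the
normalization of the timelike vector
$\sum_{\ga\in\Gamma}\zeta(\ga^{-1}p)\,\varpi(\ga)q_0$. The map
$\psi:\Omega\to\Pi$ is smooth, even and $U(m)$-invariant, and
$\psi\circ\ga=\varpi(\ga)\circ\psi$. Let $\beta$ be a primitive of the area
form of $\Pi$, and from now on set
$$
\al=\psi^*\beta.
$$
Since $\varpi(\ga)^*\beta-\beta$ is exact on $\Pi$, there are
$U(m)$-invariant functions $f_\ga$ with
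\begin{equation}\label{fgamma}
\ga^*\al-\al=df_\ga,\qquad\ga\in\Gamma.
\end{equation}

In Sections~\ref{exist} and \ref{holonomy} we will prove the following two
propositions. Fix a H\"older exponent $a\in(0,1)$.

\begin{proposition}\label{existence}
For all sufficiently small $\ep\in\R$ there is a smooth invariant
$\gb$-trace-free symmetric 2-tensor $h_\ep$ on $\Omega$ such that
$$
g_\ep=(\gb+h_\ep)^{\ep\al}
$$
satisfies $\cO(g_\ep)=0$. The map $\ep\mapsto h_\ep$ is smooth into
$C^{n+1,a}$, and $h_0=0$, $\ka^*h_\ep=h_{-\ep}$.
\end{proposition}

\begin{proposition}\label{full}
For all sufficiently small $\ep\neq0$, the ambient connection of
$(\Omega,g_\ep)$ has holonomy algebra $\so(n+1,1)$. If $n=4$, neither
$W^+(g_\ep)$ nor $W^-(g_\ep)$ vanishes identically.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main} using Propositions~\ref{existence}
and \ref{full}]
Choose torsion-free subgroups $G_j\subset\Gamma_0$ whose indices are finite
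and tend to infinity. Set $\ep_j=2\pi/\area(\Pi/G_j)$. After discarding
finitely many $j$, both propositions apply with $\ep=\ep_j$.

The closed surface $\Pi/G_j$ carries a principal circle bundle with a
connection whose curvature is $\ep_j$ times the area form. Pull it back to
$\Pi$ and trivialize it so that the connection form is $d\theta+\ep_j\beta$.
An element $\sigma\in G_j$ then acts by
$(q,\theta)\mapsto(\sigma q,\theta-u_\sigma(q))$, where
$u_\sigma:\Pi\to\R/2\pi\Z$ satisfies
$$
du_\sigma=\ep_j(\sigma^*\beta-\beta),\qquad
u_{\sigma\sigma'}=u_\sigma\circ\sigma'+u_{\sigma'}.
$$
Set $\Gamma_j=\Gamma'\cap\varpi^{-1}(G_j)$, a subgroup of finite index in
$\Gamma$. By the second identity,
$$
\ga*p=e^{-iu_{\varpi(\ga)}(\psi(p))}\,\ga p
$$
defines a new action of $\Gamma_j$ on $\Omega$. By the first identity and
\eqref{gauge}, this action preserves $g_{\ep_j}$. It also preserves
orientation. It covers the original action of $\Gamma_j$ on $D$, which is
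free, proper and cocompact. So the quotient $M_j$ is a closed connected
oriented manifold, and $g_{\ep_j}$ descends to a metric $g_j$ with
$\cO(g_j)=0$.

The circle action descends to $M_j$, and its fixed point set is
$(S^2\setminus\Lambda)/\Gamma_j$. Consequently
$\chi(M_j)=-[\Gamma:\Gamma_j]\leq-[\Gamma_0:G_j]$, which tends to $-\infty$.

By Lemma~\ref{analytic}, the ambient connection is locally isomorphic to a
real-analytic connection. Its local holonomy algebras therefore have locally
constant dimension, and so each of them equals the holonomy algebra of the
whole manifold \cite[Chapter II, \S10]{KN}. Thus (2) follows from
Proposition~\ref{full}. In the same way, Lemma~\ref{analytic} shows that the
interior of the zero set of $W^\pm$ is both open and closed. This gives (3).
\end{proof}

\section{The Linearized Obstruction}\label{linear}

The goal of this section is the following rigidity statement at the metric
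$\gb$.

\begin{proposition}\label{rigid}
Let $h$ be an invariant trace-free symmetric 2-tensor on $\Omega$ with
$\cO'h=0$. Then $h=K\xi$ for an invariant vector field $\xi$.
\end{proposition}

The odd and even parts of $h$ are handled by different methods. We begin
with an ambient computation for the odd part.

\begin{lemma}\label{factor}
There is a constant $c\neq0$ such that at the metric $g_\times$, for every
1-form $A$ on $H^3$,
$$
\cO'(A\cdot\eta)=
c\,\Bigg(\prod_{j=0}^{n/2-1}(\delta d+4j^2)\,A\Bigg)\cdot\eta.
$$
\end{lemma}

\begin{proof}
Set $\tau=t(1-\rho/2)$ and $r=t(1+\rho/2)$. The Minkowski metric
$$
\gt=-d\tau^2+\tau^2g_H+dr^2+r^2g_S
$$
has the form \eqref{normal} with $g=g_\times$. The quantity $w=1-r^2/\tau^2$
is a function of $\rho$ which vanishes to first order at $\rho=0$. Let
$$
\cA=\sum_{j=0}^{n/2-1}A_jw^j,\qquad A_0=A,
$$
where the $A_j$ are 1-forms on $H^3$ to be determined. The twisted metrics
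$\gt^{\,s\cA}$, $s\in\R$, again have the form \eqref{normal}. Their initial
metrics are $g_\times^{sA}$, with derivative $A\cdot\eta$ at $s=0$. Let
$\Ric'$ be the derivative of their Ricci tensors at $s=0$. We differentiate
the recursion described in Section~\ref{setup}. It shows that if the
tangential components of $\Ric'$ are $O(\rho^{n/2-1})$, then
$\cO'(A\cdot\eta)$ is a fixed nonzero multiple of the trace-free part of
their coefficient of order $n/2-1$.

Let $N$ be the space of the variables $(\tau,r)$ and $H^3$, with metric
$-d\tau^2+\tau^2g_H+dr^2$. The metric $\gt^{\,s\cA}$ submerses onto $N$, with
fibers $(S^{n-3},r^2g_S)$. The tensor $\Ric'$ is $U(m)$-invariant and odd. As
in \eqref{types}, it therefore equals $\cJ\cdot\eta$ for a 1-form $\cJ$ on
$N$. Now $V$ is a Killing field with dual form $V^\flat=r^2(\eta+s\cA)$, and
so $\Ric(V,\cdot)=\frac12\delta dV^\flat$. The purely horizontal part of
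$dV^\flat$ is $sr^2d\cA$, and the fibers have volume proportional to
$r^{n-3}$. Pairing with compactly supported 1-forms on $N$ gives
$$
2\cJ=r^{3-n}\,\delta_N\big(r^{n-1}d\cA\big).
$$
The part $\cJ_H$ of $\cJ$ tangent to $H^3$ is thus given by
\[
\begin{split}
-2\cJ_H&=r^2\Big[r^{1-n}\pa_r\big(r^{n-1}\pa_r\cA\big)
-\tau^{-1}\pa_\tau\big(\tau\pa_\tau\cA\big)-\tau^{-2}\delta d\cA\Big]\\
&=4(1-w)\Big[w(1-w)\pa_w^2\cA+\big(1-\tfrac n2-w\big)\pa_w\cA
-\tfrac14\delta d\cA\Big],
\end{split}
\]
where $\delta d$ now acts on $H^3$. The coefficient of $w^j$ in the last
bracket is
$$
(j+1)\big(j+1-\tfrac n2\big)A_{j+1}-\big(j^2+\tfrac14\delta d\big)A_j.
$$
For $j<n/2-1$ we choose $A_{j+1}$ to make this vanish. For $j=n/2-1$ the
first term is absent, and the second is a nonzero multiple of
$\prod_{j=0}^{n/2-1}(\delta d+4j^2)A$.
\end{proof}

\begin{lemma}\label{odd}
If $h$ is as in Proposition~\ref{rigid} and is odd, then $h=K\xi$ for a
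vector field $\xi$ on $\Omega$.
\end{lemma}

\begin{proof}
Relative to $g_\times$ we have $h=A\cdot\eta$, where $A$ is a 1-form on the
hyperbolic manifold $X=H^3/\Gamma'$. In stereographic coordinates, the
half-space $\{y=(r,0,\dots,0),\ r\geq0\}$ is a slice for $U(m)$, and
$g_H=r^{-2}(|dz|^2+dr^2)$ on it. We give $D$ the smooth structure of these
slices. Then $X$ is the interior of the compact manifold
$\overline X=D/\Gamma'$.

We claim that $A$ extends smoothly to $\overline X$. Let $\nu$ be the
coordinate vector field of $\operatorname{Im}y_1$. Relative to the Euclidean
metric, $h(v,\nu)=rA(v)$ for $v$ tangent to the slice. The left side is
smooth, and it vanishes at $r=0$ by $U(m)$-invariance. This proves the claim.

A smooth $p$-form on $\overline X$ is $O(r^p)$ in the hyperbolic norm, as are
all its hyperbolic covariant derivatives, while the volume form is
$r^{-3}dz\,dr$. So $F=dA$ and all its covariant derivatives lie in $L^2(X)$.
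Applying $d$ to the equation in Lemma~\ref{factor} gives
$$
\prod_{j=0}^{n/2-1}(d\delta+4j^2)\,F=0.
$$
Pair this with $F$ and integrate by parts. The result is a sum of
nonnegative terms, one of which is a positive multiple of $\|\delta F\|^2$.
Hence $\delta F=0$. If $r$ now denotes a global defining function for
$\pa\overline X$, it follows that
$$
\int_{r>s}|F|^2\,dv=\pm\int_{r=s}A\wedge *F=O(s\cdot s^2\cdot s^{-2})=O(s).
$$
So $F=0$, and $A=df$ for a smooth function $f$ on the contractible manifold
$D$. The vector field $\xi=fV$ is locally Lipschitz on $\Omega$ and satisfies
$K\xi=h$ off the axis. It is smooth because $K^*K$ is elliptic.
\end{proof}

For the even part we use the following special case of Matsumoto's formula
\cite{Ma} for the linearization of $\cO$ at an Einstein metric. On the unit
sphere $S^n$, the restriction of $\cO'$ to trace-free, divergence-free
tensors is a nonzero multiple of
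\begin{equation}\label{sphere}
\prod_{j=0}^{n/2-1}\big(\nabla^*\nabla+2+2j(n-2j-1)\big).
\end{equation}
Each factor is strictly positive.

\begin{lemma}\label{even}
If $h$ is as in Proposition~\ref{rigid} and is even, then $h=K\xi$ for a
vector field $\xi$ on $\Omega$.
\end{lemma}

\begin{proof}
The conformally invariant norm $|h|$ is bounded on $\Omega$, by
cocompactness. So $h$ defines a bounded measurable tensor on $S^n$. The
distribution
$$
\cS(\varphi)=\int_{S^n}\langle h,\cO'\varphi\rangle\,dv,
$$
defined on trace-free tensors $\varphi$, is supported in $\Lambda$. It is
invariant under $U(m)$ and $\ka$, and it annihilates the range of $K$. We
will show that $\cS=0$. Use stereographic coordinates from a point of
$S^2\setminus\Lambda$, together with the Euclidean metric $g_E$. Then
$\Lambda$ is a compact subset of $\{y=0\}$, and we need only consider
$\varphi$ with compact support in this chart.

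Suppose first that $\varphi=O(|y|^2)$. Choose cutoff functions $\chi_s$,
equal to $1$ near $\Lambda$ and supported within distance $s$ of $\Lambda$,
with $|\pa^k\chi_s|\leq C_ks^{-k}$. The operator $\cO'$ has order $n$, and
$|y|\leq s$ on the support of $\chi_s$. Hence
$|\cO'(\chi_s\varphi)|\leq Cs^{2-n}$, and
$$
|\cS(\varphi)|=|\cS(\chi_s\varphi)|\leq
Cs^{2-n}\cdot s^{n-2}\area\{z\in\R^2:\operatorname{dist}(z,\Lambda)\leq s\}.
$$
This tends to $0$ with $s$, because $\Lambda$ is compact and has area zero.
So $\cS(\varphi)=0$.

Now let $\varphi$ be arbitrary. By averaging, we may assume that it is even
and $U(m)$-invariant. Use indices $p,q$ for $z$ and $\mu,\nu$ for the real
coordinates of $y$. A real linear map of $\C^m$ which commutes with $U(m)$
and $\ka$ is a real scalar. Therefore, modulo $O(|y|^2)$,
$$
\varphi_{pq}=k_{pq}(z),\qquad\varphi_{p\mu}=b_p(z)y_\mu,\qquad
\varphi_{\mu\nu}=e(z)\delta_{\mu\nu}.
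$$
For the vector field
$\xi=\big(u^p(z)+|y|^2w^p(z)\big)\pa_p+v(z)y^\mu\pa_\mu$, the corresponding
components of $\mathcal L_\xi g_E$ are
$$
\pa_pu_q+\pa_qu_p,\qquad(\pa_pv+2w_p)y_\mu,\qquad2v\delta_{\mu\nu}.
$$
We can choose $u$ so that $k_{pq}-\pa_pu_q-\pa_qu_p=f\delta_{pq}$ for some
function $f(z)$, since this is an inhomogeneous Cauchy--Riemann equation for
$u$. Then choose $v$ and $w$ so that $2v=e-f$ and $2w_p=b_p-\pa_pv$. We obtain
$\varphi-\mathcal L_\xi g_E=fg_E+O(|y|^2)$, and so $\varphi-K\xi=O(|y|^2)$.
Cutting $\xi$ off away from $\Lambda$ and using the previous paragraph gives
$\cS(\varphi)=\cS(K\xi)=0$.

Thus $\cO'h=0$ on all of $S^n$ in the sense of distributions. Decompose
$h=K\xi+h'$ in $L^2$ of the round sphere, with $K^*h'=0$. Then $\cO'h'=0$, so
$h'=0$ by \eqref{sphere}. The vector field $\xi$ is smooth on $\Omega$ because
$K^*K$ is elliptic.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigid}]
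The odd and even parts of $h$ satisfy the same hypotheses as $h$. So by
Lemmas~\ref{odd} and \ref{even}, $h=K\xi$ for some vector field $\xi$ on
$\Omega$. By averaging we may assume that $\xi$ is $U(m)$-invariant. For
$\ga\in\Gamma$, the difference $\ga_*\xi-\xi$ is a $U(m)$-invariant conformal
Killing field on the connected set $\Omega$. By Liouville's theorem it lies
in the centralizer of $U(m)$ in $\so(n+1,1)$, which is $\so(3,1)\oplus\R V$.
These differences form a cocycle, and by Lemma~\ref{group}(3) it is a
coboundary. Subtracting an element of $\so(3,1)\oplus\R V$ from $\xi$
therefore makes it invariant.
\end{proof}

\begin{remark}
When $n=4$ there is a shorter route to Lemmas~\ref{odd} and \ref{even}. At a
conformally flat metric, $\cO'$ is then a nonzero multiple of $(W')^*W'$,
where $W'$ is the linearized Weyl tensor. Integration by parts on
$\Omega/\Gamma'$ gives $W'h=0$. So $h$ is locally in the range of $K$, and
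hence globally, as $\Omega$ is simply connected.
\end{remark}

\section{Existence}\label{exist}

In this section we prove Proposition~\ref{existence}. For an invariant metric
$g$ on $\Omega$, set
$$
\cO_\ep(g)=\cO(g^{\ep\al})^{-\ep\al}.
$$
By \eqref{gauge} and the naturality of $\cO$, this tensor is unchanged when
$\al$ is replaced by $\al+df$ with $f$ a $U(m)$-invariant function. It
follows from \eqref{fgamma} that $\cO_\ep(g)$ is invariant, even though
$g^{\ep\al}$ is not. This is what allows us to work on a fixed closed
manifold for all values of $\ep$.

Let $E^k$ denote the space of invariant $\gb$-trace-free symmetric 2-tensors
of class $C^{k,a}$. The operators $K$, $K^*$, $\cO'$ and $\tf$ below all refer
to $\gb$.

\begin{lemma}\label{iso}
The operator $L=\cO'+(KK^*)^{n/2}$ is elliptic, and $L:E^{n+1}\to E^1$ is an
isomorphism.
\end{lemma}

\begin{proof}
At a nonzero covector, the trace-free tensors split into the range of the
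symbol of $K$ and the kernel of the symbol of $K^*$. The symbol of
$(KK^*)^{n/2}$ is invertible on the first summand and vanishes on the second.
The symbol of $\cO'$ vanishes on the first summand by \eqref{complex}, and is
a nonzero scalar on the second by \eqref{leading}. So $L$ is elliptic.

The operator $L$ is self-adjoint on $\Omega/\Gamma'$ and commutes with the
compact group $(\Gamma/\Gamma')\times U(m)$. It is therefore enough to show
that it is injective on invariant tensors. If $Lh=0$, then applying $K^*$
gives $(K^*K)^{n/2}K^*h=0$. So $K^*h$ lies in the kernel of $K$, and hence
vanishes. It follows that $\cO'h=0$. By Proposition~\ref{rigid}, $h=K\xi$
with $\xi$ invariant. Then $K^*K\xi=0$ on $\Omega/\Gamma'$, so $h=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{existence}]
Define
$$
\Phi(\ep,h)=\tf\cO_\ep(\gb+h)+(KK^*)^{n/2}h.
$$
Norms of invariant tensors can be measured on a fixed compact subset of
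$\Omega$, on which $\al$ and its derivatives are bounded. So $\Phi$ is a
smooth map from a neighborhood of the origin in $\R\times E^{n+1}$ to $E^1$.
We have $\Phi(0,0)=0$, and the derivative with respect to $h$ at the origin is
$L$. By Lemma~\ref{iso} and the implicit function theorem, for small $\ep$
there is a unique small $h_\ep$ with $\Phi(\ep,h_\ep)=0$. It depends smoothly
on $\ep$, and $h_0=0$. The equation is elliptic at $h_\ep$, so $h_\ep$ is
smooth. Since $\ka$ preserves $\gb$ and $\al$ and reverses $V$, we have
$\ka^*\Phi(\ep,h)=\Phi(-\ep,\ka^*h)$.Uniqueness gives $\ka^*h_\ep=h_{-\ep}$.

It remains to show that $S=\cO_\ep(g)$ vanishes, where $g=\gb+h_\ep$. The
equation $\Phi=0$ says that
$$
S=-K\xi+f\gb,\qquad\xi=K^*(KK^*)^{n/2-1}h_\ep,
$$
for some function $f$. Note that $\xi$ is orthogonal to the kernel of $K$ on
$\Omega/\Gamma'$. The obstruction tensor is trace-free, so $\tr_gS=0$. Since
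$g-\gb=O(\ep)$ in $C^{n+1,a}$, this gives
$\|f\|_{C^{1,a}}\leq C|\ep|\,\|\xi\|_{C^{2,a}}$. The obstruction tensor is
also divergence-free, so
$$
\operatorname{div}_{g_\ep}\big(S^{\ep\al}\big)=0.
$$
On the fixed compact set, the left side is a first order operator applied to
$S$, whose coefficients differ from those of $\operatorname{div}_{\gb}$ by
$O(\ep)$ in $C^{0,a}$. Consequently
$$
\|K^*K\xi\|_{C^{0,a}}\leq C|\ep|\,\|\xi\|_{C^{2,a}}.
$$
On the other hand, $\|\xi\|_{C^{2,a}}\leq C\|K^*K\xi\|_{C^{0,a}}$ by the
Schauder estimate on the orthogonal complement of the kernel of $K$. For
small $\ep$ we conclude that $\xi=0$. Then $f=0$ and $S=0$.
\end{proof}

\section{Ambient Holonomy}\label{holonomy}

We now prove Proposition~\ref{full}. Let $\dot g$ and $\dot W$ be the
derivatives of $g_\ep$ and of its Weyl tensor at $\ep=0$. The first step is to
show that $\dot W$ mixes the two factors of $H^3\times S^{2m-1}$.

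\begin{lemma}\label{mixed}
There are vectors $v_1,v_2,v_3$ tangent to the factor $H^3$ at some point of
$H^3\times S^{2m-1}$ such that $\dot W(v_1,v_2,v_3,V)\neq0$.
\end{lemma}

\begin{proof}
Since $\ka^*h_\ep=h_{-\ep}$, the derivative of $h_\ep$ at $\ep=0$ is odd. By
\eqref{types}, relative to $g_\times$ we have $\dot g=A\cdot\eta$, where
$A-\al$ is a $\Gamma$-invariant 1-form on $H^3$. The 2-form $F=dA$ is
$\Gamma$-invariant. Regard $\psi$ as a map on $H^3$. Its restriction to $\Pi$
is $\Gamma_0$-equivariant, and so is equivariantly homotopic to the identity
along geodesics. If $G\subset\Gamma_0$ is torsion-free and of finite index,
then
$$
\int_{\Pi/G}F=\int_{\Pi/G}\psi^*d\beta=\area(\Pi/G).
$$
Hence $F\neq0$.

The Weyl tensor vanishes at $\ep=0$. So up to a positive factor we can
compute $\dot W$ from the family $g_\times^{\ep A}$. For these metrics the
projection to $H^3$ is a Riemannian submersion, and $V$ is a unit Killing
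field with $dV^\flat=d\eta+\ep F$. The form $d\eta$ annihilates horizontal
vectors and $F$ annihilates vertical vectors. The Killing identity
$\nabla_k(dV^\flat)_{ij}=\pm2R_{ijkl}V^l$ therefore gives
$$
R_{ijkl}V^l=\pm\tfrac{\ep}{2}\nabla_kF_{ij}
$$
for horizontal indices $i,j,k$, where the derivative on the right is that of
$H^3$. For such indices, $W_{ijkl}V^l$ differs from $R_{ijkl}V^l$ by an
expression of the form $g_{ik}b_j-g_{jk}b_i$.

If the lemma were false, we would thus have
$\nabla_kF_{ij}=g_{ik}b_j-g_{jk}b_i$ on $H^3$ for some 1-form $b$. This says
that $\nabla(*F)$ is skew, so that $*F$ is dual to a $\Gamma$-invariant
Killing field of $H^3$. By Lemma~\ref{group}(2) and Schur's lemma, the only
element of $\so(3,1)$ which commutes with $\Gamma$ is zero. This contradicts
$F\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{full}]
Regard the ambient connections $\nabla^\ep$ of the metrics $g_\ep$ as
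connections on the fixed bundle $\cT=\R\oplus T\Omega\oplus\R$. They converge
to $\nabla^0$ in $C^1$ on compact sets as $\ep\to0$. The ambient space of
$\gb$ is Minkowski space, so $(\cT,\nabla^0)$ is the trivial flat bundle with
fiber $\R^{n+1,1}$. Fix $o\in\Omega$, and let
$\fh_\ep\subset\operatorname{End}\cT_o$ be the holonomy algebra of
$\nabla^\ep$.

Suppose that $\dim\fh_\ep<\dim\so(n+1,1)$ along a sequence of nonzero $\ep$
tending to $0$. Passing to a subsequence, we may assume that the $\fh_\ep$
have constant dimension and converge in the Grassmannian. The limit is a
proper subalgebra $\fh\subset\so(n+1,1)$.

We claim that $\fh$ is normalized by $\Gamma\times U(m)$. An isometry of
$g_\ep$ acts on $\cT$ preserving $\nabla^\ep$. Its action on $\cT_o$,
followed by parallel transport back to $o$, therefore normalizes $\fh_\ep$.
The elements of $U(m)$ are isometries of $g_\ep$. By \eqref{gauge} and
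\eqref{fgamma}, so are the maps $\ga\circ R_{-\ep f_\ga}$ for $\ga\in\Gamma$,
and these converge to $\ga$ as $\ep\to0$. If the paths back to $o$ are chosen
to converge, the resulting linear maps converge to the standard action on
$\R^{n+1,1}$. This proves the claim.

Decompose
$$
\so(n+1,1)=\fl\oplus\fm,\qquad\fl=\so(3,1)\oplus\so(2m),\qquad
\fm=\R^{3,1}\otimes_\R\C^m.
$$
These are the eigenspaces of $-1\in U(m)$, so
$\fh=(\fh\cap\fl)\oplus(\fh\cap\fm)$. A $U(m)$-invariant real subspace of
$\fm$ is a complex subspace. By Lemma~\ref{group}(2), $\fm$ is irreducible
under $\Gamma\times U(m)$. Since $\fm$ generates $\so(n+1,1)$ and $\fh$ is
proper, we conclude that $\fh\subset\fl$.

The curvature endomorphisms of $\nabla^\ep$ at any point, transported to $o$,
lie in $\fh_\ep$. Dividing by $\ep$ and passing to the limit, we find that
the derivative of the curvature at $\ep=0$ takes values in $\fh$, and hence in
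$\fl$. At a point $(x,y)\in H^3\times S^{2m-1}$, the vector $T$ is a multiple
of $(x,y)$. A vector $v_3$ tangent to $H^3$ is represented in $T^\perp$ by an
element of $\R^{3,1}$, and $V$ is represented by a multiple of $iy\in\C^m$.
Elements of $\fl$ preserve these two orthogonal subspaces. So \eqref{weyl}
gives $\dot W(\cdot,\cdot,v_3,V)=0$ everywhere, contrary to
Lemma~\ref{mixed}. This proves the first assertion.

Finally let $n=4$. Then $\ka$ reverses the orientation of $\Omega$. It
preserves $\gb$ and satisfies $\ka^*\dot W=-\dot W$, so it carries $\dot W^+$
to $-\dot W^-$. Since $\dot W\neq0$, neither $\dot W^+$ nor $\dot W^-$
vanishes identically. As $W^\pm(g_\ep)=\ep\dot W^\pm+o(\ep)$, the same holds
for $W^\pm(g_\ep)$ when $\ep\neq0$ is small.
\end{proof}

\end{document}
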